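\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{questions}{Questions}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\tY}{\widetilde Y}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Residually finite amenable groups with property FW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an infinite finitely generated amenable group can have property FW, answering a question of Cornulier. The examples are residually finite, and none of their infinite Schreier graphs has polynomial growth.
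\end{abstract}

\maketitle

\section{Introduction}

A subset $A$ of a $G$--set is \emph{commensurated} if $gA\triangle A$ is finite for all $g\in G$. It is \emph{transfixed} if it differs from a $G$--invariant subset by a finite set. The group $G$ has \emph{property FW} if commensurated subsets of $G$--sets are always transfixed. For finitely generated $G$ this says that no connected Schreier graph of $G$ has more than one end. Equivalently, every action of $G$ on a CAT(0) cube complex, of any dimension, has a fixed point (see \cite{Cor1}).

Property (T) implies FW. The converse fails: $\mathrm{SL}_2(\Z[\sqrt2])$ has both FW and the Haagerup property \cite{Cor2}. Cornulier \cite{Cor1} asked whether an infinite finitely generated group with FW can even be amenable. The familiar amenable groups have two-ended Schreier graphs. This is so for the infinite finitely generated elementary amenable groups, for the Grigorchuk group, and for the simple groups of Juschenko--Monod \cite{JM} and Nekrashevych \cite{Nek}.

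\begin{mtheorem}
Let $G_0=\langle S\rangle$, with $S$ finite, be a non-elementary hyperbolic group acting properly and cocompactly on a CAT(0) cube complex, for instance a free group of rank two. Then $G_0$ has an infinite quotient $G$ that is amenable, residually finite, and has property FW.

Moreover, given $f\colon\mathbb N\to[1,\infty)$ with $\frac1n\log f(n)\to0$, one can choose $G$ so that, for infinitely many $n$, all balls of radius $n$ in all infinite connected Schreier graphs of $(G,S)$ have more than $f(n)$ vertices.
\end{mtheorem}

This answers Cornulier's question; we know of no earlier example, residually finite or not. Taking $f(n)=e^{\sqrt n}$ excludes all infinite Schreier graphs of polynomial growth. The construction also shows that Shalom's theorem \cite{Sha}, that groups with property (T) are quotients of finitely presented ones, has no analogue for FW.

\begin{corollary}
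The group $G$ is not a quotient of any finitely presented group with property FW.
\end{corollary}

Our growth bound holds only along a sequence of radii, and $G$ is not finitely presented. The following therefore remain unanswered here.

\begin{questions}
Is there an infinite finitely generated amenable group all of whose infinite connected Schreier graphs have exponential growth, or are transient? Is there an infinite finitely presented amenable group with property FW?
\end{questions}

The framework comes from Osajda's construction of residually finite non-exact groups \cite{Osa}. We build $G$ as a limit of cubulated hyperbolic groups. Each of them is residually finite by the theorems of Agol and Wise, and all later relators are chosen in the kernels of the finite quotients found so far, so these quotients survive in the limit.

We alternate two kinds of steps. The first creates a F{\o}lner set by making a quasiconvex subgroup finite. (For earlier amenable limits of hyperbolic groups see \cite{OOS}.) The second destroys all essential cuts of size at most $k$ in all Schreier graphs. By compactness, it suffices to arrange that finitely many given subgroups acquire finite index. For arbitrary hyperbolic quotients this can be done by Olshanskii's method \cite{Ols}, and for Golod--Shafarevich groups there is a related technique of Ershov and Jaikin-Zapirain \cite{EJ}. We need the quotient to be cubulated. Cubical small cancellation \cite{Wise,FW,Are} extends the old walls to the quotient, while our purpose is to get rid of walls, and the subgroups in question may well stabilize them. So we first change the cubulation, using a variant of the hyperplane bending of Fioravanti and Hagen \cite{FH}.

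Section~\ref{s:prel} collects the results we quote and one separability lemma. The two kinds of steps are developed in Section~\ref{s:quot} and put together in Section~\ref{s:constr}.

\section{Preliminaries}\label{s:prel}

\subsection{Cube complexes}
We use the path metric $d$ of the $1$--skeleton, and geodesics are edge paths. The carrier of a hyperplane $V$ is $N(V)$. Recall that in a CAT(0) cube complex carriers, their two sides, and intervals are convex, and that any three vertices have a median. Finitely many pairwise intersecting convex subcomplexes have a common vertex (the Helly property). For a set $\cS$ of hyperplanes, the \emph{region} of $\cS$ containing a vertex $o$ is the convex subcomplex spanned by the vertices that no member of $\cS$ separates from $o$.

An action is \emph{geometric} if it is proper and cocompact. Given such an action, we always pass to the cubical subdivision. Then no element swaps the sides of a hyperplane, so we may label these sides \emph{negative} and \emph{positive} in an invariant way. Moreover, every element of infinite order translates along a bi-infinite geodesic, its \emph{axis} \cite{Hag}.

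A \emph{wall} is a partition of the vertex set into two nonempty parts. It \emph{cuts} the edges joining the two parts. We use Sageev's construction in the following form.

\begin{lemma}[{\cite{Sag}, \cite[Theorem 5.2 and Lemma 7.2]{HrW}}]\label{l:sageev}
Let a hyperbolic group $G$ act geometrically on a CAT(0) cube complex, and let $\mathcal W$ be a union of finitely many orbits of walls. Suppose that each edge is cut by finitely many of these walls, that the edges cut by any one of them form a quasiconvex set, and that the number of them separating two vertices grows at least linearly with the distance. Then $G$ acts geometrically on a CAT(0) cube complex whose hyperplanes correspond equivariantly to the members of $\mathcal W$.
\end{lemma}

\subsection{Cubulated hyperbolic groups}
A hyperbolic group is \emph{cubulated} if it acts geometrically on a CAT(0) cube complex. This passes to finite index subgroups and overgroups (see \cite{BW} and \cite[Chapter 7]{Wise}), and by Agol's theorem \cite{Agol} it is equivalent to being virtually compact special. Such groups are residually finite and virtually torsion-free, and their quasiconvex subgroups are separable \cite{HW}. Consequently, double cosets of quasiconvex subgroups are closed in the profinite topology \cite{Min}. For $a$ of infinite order, $E(a)$ denotes the maximal virtually cyclic subgroup containing $a$. It is the stabilizer of the pair of fixed points of $a$ in the boundary.

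\begin{theorem}\label{t:wise}
Let $G$ be a cubulated hyperbolic group.
\begin{enumerate}
\item For every quasiconvex $H\leqslant G$ there is $M\lhd G$ with $M\leqslant\ncl H$ such that $G/M$ is a cubulated hyperbolic group in which $H$ has finite image.
\item Every almost malnormal quasiconvex $P\leqslant G$ has a finite index normal subgroup $\dot P$ with the following property. If $N\lhd P$, $N\leqslant\dot P$, and $P/N$ is a cubulated hyperbolic group, then $G/\ncl N$ is a cubulated hyperbolic group, and $P/N$ embeds in it as an almost malnormal subgroup.
\end{enumerate}
\end{theorem}

Part (2) is Wise's Malnormal Special Quotient Theorem, in the form of \cite[Corollary 2.8]{AGM}, together with the Dehn filling theorem \cite{Osin,GM}. Part (1) is Wise's Special Quotient Theorem \cite[Chapter 12]{Wise}. It is also the outcome of the induction on height in \cite[Appendix A]{Agol}, when the Malnormal Special Quotient Theorem is applied at each step.

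\begin{theorem}[{\cite[Lemma 3.4 and Theorem 3.5]{FW}}]\label{t:fw}
Let a hyperbolic group $G$ act freely and cocompactly on a CAT(0) cube complex. Let $r_1,\dots,r_J$ generate maximal cyclic subgroups of $G$, and let $\tY_j$ be a convex subcomplex on which $\langle r_j\rangle$ acts cocompactly. Put $Y_j=\tY_j/\langle r_j\rangle$, and let $\|Y_j\|$ be the length of its shortest essential closed edge path. Assume the following for every $j$.
\begin{enumerate}
\item $Y_j$ deformation retracts to a closed edge path that lifts to a bi-infinite geodesic. Each hyperplane of $Y_j$ has contractible complement and an embedded carrier of diameter less than $\|Y_j\|/20$.
\item The intersection of $\tY_j$ with the carrier of a hyperplane disjoint from it has diameter less than $\|Y_j\|/20$. So does $\tY_j\cap g\tY_{j'}$, unless $j'=j$ and $g\in\langle r_j\rangle$.
\end{enumerate}
Then $G/\ncl{r_1,\dots,r_J}$ is hyperbolic and acts freely and cocompactly on a CAT(0) cube complex. In particular, it is torsion-free.
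\end{theorem}

Serre's property FA passes to quotients, to finite index overgroups and to extensions, and infinite virtually cyclic groups do not have it \cite{Serre}. We fix a non-elementary torsion-free cubulated hyperbolic group $\Sigma_0$ with FA. One of Pride's $C'(1/6)$ groups \cite{Pride} will do, by \cite{W04}.

\subsection{Colours}\label{s:colours}
Let a hyperbolic group $G$ act geometrically on a CAT(0) cube complex with base vertex $o$, and let $K\lhd G$ have finite index. The $K$--orbits of hyperplanes are called \emph{colours}; there are finitely many. For a colour $c$, let $x_c(v)$ be the signed number of crossings of hyperplanes of colour $c$ by a path from $o$ to the vertex $v$. There are homomorphisms $\chi_c\colon K\to\Z$ such that
\[
x_c(hv)=x_c(v)+\chi_c(h),\qquad \chi_{gc}(ghg^{-1})=\chi_c(h)\qquad(h\in K,\ g\in G).
\]
Two distinct colours \emph{conflict} if no hyperplane of one crosses a hyperplane of the other. The next lemma is a separability argument of the kind used in \cite{HW}.

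\begin{lemma}\label{l:colours}
Let $R\geqslant0$ and let $a_1,\dots,a_m\in G$ have infinite order. The following hold for all $K$ contained in a suitable finite index subgroup of $G$.
\begin{enumerate}
\item Distinct hyperplanes whose carriers are at distance at most $R$ have distinct colours.
\item If two such hyperplanes do not cross, then their colours conflict.
\item If $1\neq t\in K$ is conjugate in $G$ to a power of some $a_i$, then $\chi_c(t)\neq0$ for some $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an axis $A_i$ of $a_i$ and a hyperplane $V_i$ crossing it. Consider the following subsets of $G$:
\begin{itemize}
\item $\{g: gV\neq V,\ d(N(V),N(gV))\leqslant R\}$, for each hyperplane $V$;
\item $\{g: gV'\text{ crosses }V\}$, for each pair $V,V'$ as in (2);
\item $\{g: A_i\text{ crosses }gV_i\text{ and }V_i\text{ with opposite signs}\}$, for each $i$.
\end{itemize}
None contains $1$. Each is a finite union of double cosets of quasiconvex subgroups, because hyperplane stabilizers act cocompactly on carriers and $\langle a_i\rangle$ acts cocompactly on $A_i$. Up to conjugation there are finitely many of these sets, so some finite index normal subgroup misses them all. For $K$ inside it, (1) and (2) are immediate. Also, $A_i$ crosses hyperplanes of the colour $c$ of $V_i$ with only one sign, so $\chi_c$ is nonzero on the nontrivial powers of $a_i$ lying in $K$. Conjugating gives (3).
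\end{proof}

By (1), the function $x_c$ is constant on the negative side of the carrier of a hyperplane $V$ of colour $c$. So is $x_{c'}$ if $c'$ conflicts with $c$. We denote these values by $x_c(V)$ and $x_{c'}(V)$.

\section{Quotients}\label{s:quot}

\subsection{Changing the cubulation}

\begin{proposition}\label{p:transverse}
Let $G$ be a cubulated hyperbolic group and let $a_1,\dots,a_m\in G$ have infinite order. Then $G$ acts geometrically on a CAT(0) cube complex in which no nontrivial power of any $a_i$ stabilizes a hyperplane.
\end{proposition}

\begin{proof}
Start with any geometric action on a CAT(0) cube complex $X$. Let $\delta\geqslant1$ be an integer such that geodesic triangles in $X^{(1)}$ are $\delta$--slim. Let $\nu$ bound the number of hyperplanes whose carriers meet a ball of radius $3\delta$. Put $L=2\nu+1$ and $R=L+8\delta+3$, take $K$ from Lemma~\ref{l:colours}, and let $\mathcal T\subseteq K$ be the set of all conjugates of the elements $a_i^{[G:K]}$.

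Fix a geodesic $\sigma$ of length $L$. One of its edges is dual to a hyperplane $W$ whose carrier is at distance more than $3\delta$ from both ends of $\sigma$. Take as base vertex $o$ the negative endpoint of this edge. We shall bend $W$ to a wall $w_\sigma$.

\medskip\noindent
{\bf Step 1: a sparse set of hyperplanes.} We find a set $\cS$ of hyperplanes, invariant under a finite index subgroup of $G$, such that:
\begin{enumerate}
\item[(a)] two distinct members whose carriers are at distance at most $R$ cross;
\item[(b)] $W\in\cS$, and no other member has its carrier within distance $R$ of $o$;
\item[(c)] for every $t\in\mathcal T$, an axis of $t$ crosses infinitely many members.
\end{enumerate}
The numbers $|\chi_c(t)|$, $t\in\mathcal T$, are bounded by translation lengths, so they are all smaller than some integer $\alpha$. Order the colours, and for each conflicting pair $\pi=\{c<c'\}$ put $z_\pi=x_c+\alpha x_{c'}$. Choose pairwise distinct primes $p_c$ and $p_\pi$, one for each colour and one for each conflicting pair, all greater than $4\alpha(\alpha+R+2)$.

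Let $c_0$ be the colour of $W$. Put $\rho_{c_0}=0$, and $\rho_c=\lfloor p_c/2\rfloor$ for $c\neq c_0$. For a conflicting pair $\pi=\{c,c'\}$ let $\{\rho_{\pi,c},\rho_{\pi,c'}\}=\{0,\lfloor p_\pi/2\rfloor\}$, where $0$ is assigned to $c_0$ if $c_0\in\pi$. A hyperplane $V$ of colour $c$ belongs to $\cS$ if
\[
x_c(V)\equiv\rho_c \pmod{p_c}\quad\text{and}\quad z_\pi(V)\equiv\rho_{\pi,c}\pmod{p_\pi}\ \text{ for all }\pi\ni c.
\]
This set is invariant under the finite index subgroup of $K$ on which every $\chi_c$ is divisible by all the chosen primes.

Suppose that $V,V'\in\cS$ violate (a). By Lemma~\ref{l:colours} their colours form a conflicting pair $\pi$. Then $|z_\pi(V)-z_\pi(V')|\leqslant\alpha(R+2)$, whereas this difference is congruent to $\pm\lfloor p_\pi/2\rfloor$. This is impossible.

Clearly $W\in\cS$. Let $V\neq W$ have colour $c$ and carrier within distance $R$ of $o$. Then $c\neq c_0$ by Lemma~\ref{l:colours}(1), and $|x_c(V)|\leqslant R+1$, so $V\notin\cS$. This gives (b).

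For (c), choose $c$ with $\chi_c(t)\neq0$ and a hyperplane $V$ of colour $c$ crossing the axis. The condition $t^kV\in\cS$ is a system of linear congruences in $k$ with distinct prime moduli. Its coefficients are $\chi_c(t)$ and the numbers $\chi_{c_1}(t)+\alpha\chi_{c_2}(t)$ for the conflicting pairs $\{c_1<c_2\}$ containing $c$. By the choice of $\alpha$ they are nonzero and smaller than $\alpha^2$ in absolute value. The Chinese remainder theorem gives infinitely many solutions.

\medskip\noindent
{\bf Step 2: the wall.} Let $C$ be the region of $\cS$ containing $o$. Call $V\in\cS$ a \emph{facet} if $N(V)$ meets $C$. Let $\cF$ be the smallest set of facets that contains $W$ and contains every facet crossing one of its members. Let $U$ be the set of vertices separated from $C$ by a member of $\cF$, and put
\[
w_\sigma=\{U,\,X^{(0)}\setminus U\},\qquad Z=\bigcup_{V\in\cF}\bigl(N(V)\cap C\bigr).
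\]

The edges cut by $w_\sigma$ are exactly the edges that are dual to a member of $\cF$ and have an endpoint in $C$. Such edges are obviously cut. Conversely, an edge from $y\notin U$ to a vertex of $U$ is dual to some $V\in\cF$. If $y\notin C$, some facet $V'\neq V$ separates $y$ from $C$. As $N(V)$ contains $y$ and meets $C$, the facet $V'$ crosses $V$. Then $V'\in\cF$ and $y\in U$, a contradiction. In particular, the vertices of $Z$ are precisely the vertices outside $U$ that have a neighbour in $U$.

If $V,V'\in\cF$ cross, then $N(V)\cap N(V')\cap C\neq\emptyset$ by the Helly property. Thus $Z$ is connected. Let $y\in N(V)\cap C$ and $y'\in N(V')\cap C$ be at distance at most $R$, where $V,V'\in\cF$. By (a), the two convex sets share a vertex $z$. The median of $y,y',z$ lies in both of them, so $y$ and $y'$ are joined by a geodesic of $X$ lying in $Z$. Hence shortest paths in $Z$ are $(R-2)$--local geodesics of $X^{(1)}$. Since $R-2>8\delta$, every geodesic with endpoints in $Z$ lies in the $3\delta$--neighbourhood of $Z$, by \cite[Theorem III.H.1.13]{BH}.

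\medskip\noindent
{\bf Step 3: properties of the wall.} First, \emph{$w_\sigma$ cuts exactly one edge of any geodesic $\gamma\supseteq\sigma$, and this edge is in $\sigma$.} Let $y$ be an end of $\sigma$. A point of $Z$ within $3\delta$ of $y$ would be within $R$ of $o$, hence in $N(W)$ by (b), contrary to the choice of $W$. So $d(y,Z)>3\delta$. As $o\in Z$, Step 2 shows that $\gamma$ does not meet $Z$ at or beyond $y$. Inside $\sigma$, only the edge dual to $W$ is cut, again by (b).

Second, \emph{each edge is cut by finitely many translates of $w_\sigma$.} Indeed, $\cS$ has finitely many translates, and $gw_\sigma$ is determined by $g\cS$ together with any one edge leading from $gZ$ to $gU$.

Third, \emph{no nontrivial power of an element $t\in\mathcal T$ stabilizes $w_\sigma$.} Otherwise some $t^u$, $u>0$, preserves $U$, and hence the vertex set of $Z$. Then all the vertices $t^{uk}o$, $k\in\Z$, lie in $C$. They stay at a constant distance from the axis of $t$, so by (c) some two of them are separated by a member of $\cS$. This is a contradiction.

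Now carry this out for one $\sigma$ in each of the finitely many $G$--orbits of geodesics of length $L$, and let $\mathcal W$ consist of all translates of the resulting walls. Subdividing a geodesic from $v$ to $v'$ into segments of length $L$ and using the first property, we find $\lfloor d(v,v')/L\rfloor$ distinct walls separating $v$ from $v'$. Lemma~\ref{l:sageev} and the third property finish the proof.
\end{proof}

\subsection{Giving subgroups finite index}

\begin{proposition}\label{p:index}
Let $G$ be a cubulated hyperbolic group, and let $K\leqslant G^\circ$ be finite index normal subgroups of $G$, with $G^\circ$ torsion-free and $G^\circ/K$ non-abelian. Let $H_1,\dots,H_m$ be non-elementary subgroups of $G$, where $H_i$ contains an element $a_i$ of infinite order with $E(a_i)$ cyclic. Then there is $M\lhd G$ with $M\leqslant K$ such that $G/M$ is a non-elementary cubulated hyperbolic group, $G^\circ/M$ is torsion-free, and $K\leqslant H_iM$ for all $i$.
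\end{proposition}

\begin{proof}
Let $X$ be the cube complex given by Proposition~\ref{p:transverse}. After passing to powers, the $a_i$ lie in $K$ and have the same translation length $\tau$ on $X$. Choose $b_i\in(H_i\cap K)\setminus E(a_i)$. Choose also a finite generating set $T_i$ of $K$ disjoint from $E(a_i)$: take any one containing $b_i$ and replace each $t\in E(a_i)$ by $b_it$. List the triples $(a_i,b_i,t)$, for $i\leqslant m$ and $t\in T_i$, and rename them $(a_j,b_j,t_j)$, $1\leqslant j\leqslant J$. For large $n$ put
\[
r_j=a_j^{e_{j,1}}\,b_j\,a_j^{e_{j,2}}\,b_j\cdots b_j\,a_j^{e_{j,n}}\,t_j,\qquad e_{j,l}=n(jn+l),
\]
and $M=\ncl{r_1,\dots,r_J}$. Then $M\leqslant K\leqslant H_iM$ for all $i$. The exponents are pairwise distinct multiples of $n$ between $n^2$ and $(J+1)n^2$. Below, \emph{bounded} means bounded independently of $n$.

Fix an axis $A_j$ of $a_j$ and a vertex $o_j$ on it. Translates of the $A_j$ are called \emph{lines}, and two lines are \emph{parallel} if they have the same pair of endpoints. Since the groups $E(a_j)$ are infinite cyclic, only the identity preserves two different parallelism classes. For each $\rho$, the $\rho$--neighbourhoods of two non-parallel lines meet in a set of bounded diameter, as in any hyperbolic group. The same holds for a line and a carrier. Indeed, if $N(V)$ passes close to $a_j^ko_j$ for too many $k$, then two of the hyperplanes $a_j^{-k}V$ coincide, contrary to the choice of $X$.

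Reading $r_j$ periodically from $o_j$ gives a bi-infinite $\langle r_j\rangle$--invariant path $\gamma_j$. It consists of \emph{segments} of lines, of lengths $\tau e_{j,l}$, joined by paths of bounded length. Consecutive segments lie on non-parallel lines, as $b_j,t_j\notin E(a_j)$, so they have bounded overlap. For large $n$, the local-to-global principle shows that $\gamma_j$ is a quasigeodesic with bounded constants. Hence $r_j$ has translation length at least a constant times $n^3$. It also follows that, for each $\rho$,
\begin{enumerate}
\item[$(*)$] the part of $\gamma_j$ within $\rho$ of the line through one of its segments lies in a bounded neighbourhood of that segment.
\end{enumerate}

\begin{claim}
For each $\rho$ there is $B$ such that the following holds for large $n$. If $g\in G$ and the $\rho$--neighbourhoods of $\gamma_j$ and $g\gamma_{j'}$ meet in a set of diameter greater than $Bn^2$, then $j=j'$ and $g\in\langle r_j\rangle$.
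\end{claim}

The two paths have subpaths at bounded Hausdorff distance, of length comparable to that diameter. Take consecutive segments $\sigma,\sigma_+$ in the middle of the subpath of $\gamma_j$. For large $B$, their distance to the ends of the subpath is a large multiple of the maximal length of a segment. All segments have length comparable to $n^2$, so $\sigma$ runs close to a single segment $\sigma'$ of $g\gamma_{j'}$ for a length comparable to $n^2$. Thus the lines through $\sigma$ and $\sigma'$ are parallel. Applying $(*)$ to both paths, we see that $\sigma$ and $\sigma'$ are at bounded Hausdorff distance. Their lengths then differ by a bounded amount, so their exponents are equal. Therefore $j=j'$ and $\sigma'=gr_j^q\sigma$ for some $q$. Replacing $g$ by $gr_j^q$, we may assume $\sigma'=g\sigma$.

In the same way, some segment $gr_j^{q'}\sigma_+$ is at bounded Hausdorff distance from $\sigma_+$ and lies on a parallel line. This segment comes boundedly close to $g\sigma$, which forces $q'=0$. So $g$ preserves the parallelism classes of the lines through $\sigma$ and $\sigma_+$, and $g=1$. The Claim follows.

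\medskip
Let $\tY_j$ be the convex hull of an axis of $r_j$. It is an increasing union of intervals between vertices of the axis, so it lies within bounded distance of the axis, and hence of $\gamma_j$. We apply Theorem~\ref{t:fw} to $G^\circ$, with the elements $gr_jg^{-1}$ and the complexes $g\tY_j$, where $g$ runs over a transversal of $G^\circ$ in $G$. These elements normally generate $M$ in $G^\circ$.

A root of $r_j$ moves $\gamma_j$ to a path at bounded Hausdorff distance from $\gamma_j$. So $\langle r_j\rangle$ is maximal cyclic, by the Claim. The Claim also shows that the intersections of translates in condition (2) have diameter $O(n^2)$, while $\|Y_j\|$ is at least a constant times $n^3$. Next, $\tY_j\cap N(V)$ has bounded diameter for \emph{every} hyperplane $V$. Otherwise the convex set $N(V)$ would follow $\gamma_j$, and hence one of its segments, for too long. This gives (2), and also the assertions about carriers in (1), for large $n$.

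The image of the axis is an embedded circle in $Y_j$ and its inclusion is a homotopy equivalence, so it is a deformation retract. Finally, a hyperplane $V$ of $\tY_j$ crosses the axis exactly once, and its $\langle r_j\rangle$--translates are pairwise disjoint in $\tY_j$. Hence the complement of its image in $Y_j$ is homeomorphic to the part of $\tY_j$ between $V$ and $r_jV$, which is convex and so contractible.

Thus $G^\circ/M$ is a torsion-free cubulated hyperbolic group. It maps onto $G^\circ/K$, so it is not cyclic and is therefore non-elementary. It has finite index in $G/M$.
\end{proof}

\subsection{Removing small cuts}

Fix $f$ as in the Main Theorem, and let $G$ be generated by a finite set $S$. We say that $G$ is \emph{$k$--rigid} if, in every action of $G$ without finite orbits, each subset $A$ with $|sA\triangle A|\leqslant k$ for all $s\in S$ is transfixed. We say that $G$ is \emph{$n$--wide} if, in every such action, all balls of radius $n$ in the Schreier graph have more than $f(n)$ vertices. Both properties pass to quotients.

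\begin{lemma}\label{l:list}
Let $\Sigma$ be a non-elementary torsion-free hyperbolic group with FA, generated by a finite set $S'$, and let $k\in\mathbb N$. There is a finite family $\cH$ of non-cyclic subgroups of $\Sigma$ with the following property. In every action of $\Sigma$ in which no member of $\cH$ fixes a point, each subset $A$ with $|sA\triangle A|\leqslant k$ for all $s\in S'$ is transfixed.
\end{lemma}

\begin{proof}
Since $\Sigma$ does not split, the Schreier graph of every cyclic subgroup has one end. For the trivial subgroup this is Stallings' theorem. For the others it is the annulus theorem of Scott and Swarup \cite{SS}: a one-ended torsion-free hyperbolic group in which an infinite cyclic subgroup has a Schreier graph with more than one end splits over an infinite cyclic subgroup.

Let $H_1,H_2,\dots$ be all the non-cyclic $2$--generated subgroups of $\Sigma$. If the lemma fails, then for each $n$ there is a $\Sigma$--set $\Omega_n$ in which none of $H_1,\dots,H_n$ fixes a point, with a non-transfixed subset $A_n$ satisfying the bound. Let $(\Omega,A)$ be a non-principal ultraproduct of the pairs $(\Omega_n,A_n)$. Then $|sA\triangle A|\leqslant k$ for $s\in S'$, and no $H_j$ fixes a point of $\Omega$. So point stabilizers in $\Omega$ are abelian, hence cyclic, and every orbit has a one-ended Schreier graph.

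It follows that $A$ meets each orbit in a finite or cofinite subset, and this subset is invariant for all but finitely many orbits. Thus $A\triangle F$ is invariant for some finite $F\subseteq\Omega$. Represent $F$ by subsets $F_n\subseteq\Omega_n$ of size $|F|$. Then $A_n\triangle F_n$ is $S'$--invariant for almost all $n$, a contradiction.
\end{proof}

\begin{proposition}\label{p:cuts}
Let $G=\langle S\rangle$ be a non-elementary cubulated hyperbolic group, let $K\lhd G$ have finite index, and let $k\in\mathbb N$. There is $M\lhd G$ with $M\leqslant K$ such that $G/M$ is a non-elementary cubulated hyperbolic group with FA that is $k$--rigid and $n$--wide for some $n\geqslant k$.
\end{proposition}

\begin{proof}
{\bf Step 1: finite normal subgroups.} Let $E$ be the maximal finite normal subgroup of $G$, and shrink $K$ so that $K\cap E=1$. Suppose that $M_1/E$ satisfies the proposition for $G/E$, $KE/E$ and $k|E|$. Put $M=M_1\cap K$. Then $M_1=ME$, so the map $G/M\to G/M_1$ has finite kernel and is injective on $K/M$. Hence $G/M$ is a non-elementary cubulated hyperbolic group with FA.

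If $G/M$ acts on $\Omega$ without finite orbits, then $G/M_1$ acts on $\Omega/E$ without finite orbits, and balls in $\Omega$ map onto balls in $\Omega/E$. If $|sA\triangle A|\leqslant k$ for all $s\in S$, then $A'=\bigcap_{e\in E}eA$ is $E$--invariant, differs from $A$ by a finite set, and satisfies $|sA'\triangle A'|\leqslant k|E|$. So $G/M$ is $n$--wide and $k$--rigid. We may therefore assume that $E=1$.

\medskip\noindent
{\bf Step 2: an almost malnormal subgroup with FA.} Since $E=1$, the group $G$ contains an almost malnormal quasiconvex free subgroup $P$ of rank two \cite[Theorem 2.24]{DGO}. Take $\dot P$ from Theorem~\ref{t:wise}(2), and shrink it so that $\dot P\leqslant K$ and $P/\dot P$ is non-abelian.

Let $K^*$ be the kernel of the map $P*\Sigma_0\to P/\dot P$ killing $\Sigma_0$. Apply Proposition~\ref{p:index} to the torsion-free group $P*\Sigma_0$, in the role of both $G$ and $G^\circ$, with the normal subgroup $K^*$ and the subgroups $P$ and $\Sigma_0$. We obtain a non-elementary torsion-free cubulated hyperbolic quotient $\Sigma$. The image of $\Sigma_0$ has finite index, so $\Sigma$ has FA. Since $PK^*=P*\Sigma_0$, the group $P$ maps onto $\Sigma$. The kernel $N$ of this map lies in $P\cap K^*=\dot P$.

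By Theorem~\ref{t:wise}(2), $G'=G/\ncl N$ is a cubulated hyperbolic group containing $\Sigma$ as an almost malnormal subgroup, and $\ncl N\leqslant K$. For $1\neq a\in\Sigma$, almost malnormality implies that the subgroup $E(a)$ of $G'$ lies in $\Sigma$. It is therefore cyclic.

\medskip\noindent
{\bf Step 3: the quotient.} Choose a finite generating set $S'$ of $\Sigma$ containing a basis of a free subgroup $F$ of rank two. Let $\ell$ bound the $S$--lengths in $G'$ of the elements of $S'$, and choose $r\geqslant k$ with $3^{r-1}>f(\ell r)$. Let $\cH$ be the family given by Lemma~\ref{l:list} for $\Sigma$, $S'$ and $\ell k$. Add to it all non-cyclic subgroups generated by two elements of $F$ of length at most $2r$ in the basis.

As $G'$ is residually finite and virtually torsion-free, the image of $K$ contains finite index normal subgroups $K'\leqslant G^\circ$ of $G'$ with $G^\circ$ torsion-free and $G^\circ/K'$ non-abelian. Proposition~\ref{p:index} gives a non-elementary cubulated hyperbolic quotient $G/M$ of $G'$, with $M\leqslant K$, in which every member of $\cH$ has image of finite index. In particular, the image of $\Sigma$ has finite index, so $G/M$ has FA.

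Let $G/M$ act on $\Omega$ without finite orbits. Then no member of $\cH$ fixes a point. Suppose that $|sA\triangle A|\leqslant k$ for all $s\in S$. Then $|sA\triangle A|\leqslant\ell k$ for all $s\in S'$, so $A$ differs by a finite set from a $\Sigma$--invariant set $A'$. The set $A'$ is commensurated and has finitely many translates under $G/M$. Their intersection is invariant and differs from $A$ by a finite set. So $G/M$ is $k$--rigid.

Finally, let $\omega\in\Omega$. The elements of $F$ of length at most $2r$ that fix $\omega$ commute pairwise, so they generate a cyclic subgroup $D$. If $u,v\in F$ have length at most $r$ and $u\omega=v\omega$, then $uD=vD$. Some edge at the base vertex of the Schreier graph $F/D$ leads into a hanging tree, so the ball of radius $r$ in that graph has at least $3^{r-1}$ vertices. Hence so does the ball of radius $\ell r$ around $\omega$ with respect to $S$. Thus $G/M$ is $\ell r$--wide.
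\end{proof}

\subsection{Creating F{\o}lner sets}

A finite nonempty subset $\Phi$ of a group generated by $S$ is \emph{$\varepsilon$--F{\o}lner} if $|\Phi s\setminus\Phi|\leqslant\varepsilon|\Phi|$ for all $s\in S$.

\begin{proposition}\label{p:folner}
Let $G=\langle S\rangle$ be an infinite cubulated hyperbolic group, let $K\lhd G$ have finite index, and let $\varepsilon>0$. There is $M\lhd G$ with $M\leqslant K$ such that $G/M$ is an infinite cubulated hyperbolic group with an $\varepsilon$--F{\o}lner set.
\end{proposition}

\begin{proof}
Fix a geometric action on a CAT(0) cube complex. Shrink $K$ so that Lemma~\ref{l:colours} holds for $R=0$ and one element of infinite order. Then $N=\bigcap_c\ker\chi_c$ is normal in $G$, and $G/N$ is infinite and virtually abelian. Choose an $\varepsilon$--F{\o}lner set $\Phi\subseteq G/N$ and a set $T\subseteq G$ mapping bijectively onto it. Whenever $t\in T$, $s\in S$ and $ts$ maps into $\Phi$, write $ts=h_{t,s}t'$ with $h_{t,s}\in N$ and $t'\in T$.

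We show that these finitely many elements $h_{t,s}$ lie in a quasiconvex subgroup of $G$ contained in $N$. Join $o$ to each $h_{t,s}o$ by a path, and let $b$ bound all the $|x_c|$ on these paths. Let $\cS$ be the $N$--invariant set of hyperplanes $V$ with $x_c(V)\in\{b,-b-1\}$, where $c$ is the colour of $V$. The region $C$ of $\cS$ containing $o$ contains our paths, and $|x_c|\leqslant b$ on $C$ for all $c$. Since $N$ permutes the regions, the stabilizer $H$ of $C$ in $N$ contains all the $h_{t,s}$. Two vertices of $C$ that lie in the same $K$--orbit and have the same values of all the $x_c$ lie in the same $N$--orbit, hence in the same $H$--orbit. So $H$ acts cocompactly on the convex subcomplex $C$, and $H$ is quasiconvex.

Take $M\leqslant\ncl H\leqslant N\leqslant K$ from Theorem~\ref{t:wise}(1). The group $G/M$ maps onto $G/N$, so it is infinite. The image of $HT$ in $G/M$ is a union of $|\Phi|$ distinct cosets of the finite image of $H$. If $ts$ maps into $\Phi$, then $Hts=Ht'$. Hence this image is $\varepsilon$--F{\o}lner.
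\end{proof}

\section{The construction}\label{s:constr}

Let $G_0$, $S$ and $f$ be as in the Main Theorem. We define normal subgroups
\[
M_0\leqslant M_1\leqslant M_2\leqslant\cdots\leqslant K_2\leqslant K_1\leqslant K_0
\]
of $G_0$, with every $K_i$ of finite index, so that the groups $G_i=G_0/M_i$ satisfy the following conditions for $i\geqslant1$:
\begin{enumerate}
\item[$(A_i)$] $G_i$ is a non-elementary cubulated hyperbolic group;
\item[$(B_i)$] $G_i$ is $i$--rigid, and $n_i$--wide for some $n_i\geqslant i$;
\item[$(C_i)$] $G_i$ has a $\frac1i$--F{\o}lner set;
\item[$(D_i)$] no nontrivial element of $G_i$ of length at most $i$ lies in $K_i/M_i$.
\end{enumerate}

\subsection{Induction basis}
Put $M_0=1$ and $K_0=G_0$. Condition $(A_0)$ is the hypothesis of the Main Theorem.

\subsection{Inductive step}
Suppose that $M_i\leqslant K_i$ have been defined and that $(A_i)$ holds. Apply Proposition~\ref{p:cuts} to $G_i$ and $K_i/M_i$, with $k=i+1$. Then apply Proposition~\ref{p:folner} to the resulting quotient and the image of $K_i$ in it, with $\varepsilon=\frac1{i+1}$. This produces $G_{i+1}=G_0/M_{i+1}$ with $M_i\leqslant M_{i+1}\leqslant K_i$, satisfying $(B_{i+1})$ and $(C_{i+1})$.

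The group $G_{i+1}$ is an infinite cubulated hyperbolic group with FA. It is therefore not virtually cyclic, and $(A_{i+1})$ holds. In particular, $G_{i+1}$ is residually finite, so we can choose a finite index normal subgroup $K_{i+1}$ with $M_{i+1}\leqslant K_{i+1}\leqslant K_i$ that satisfies $(D_{i+1})$.

\subsection{Proof of Main Theorem}
Let $M=\bigcup_iM_i$ and $G=G_0/M$. If $G$ were finite, it would be finitely presented and so equal to some $G_i$, contrary to $(A_i)$. Thus $G$ is infinite.

We have $M\leqslant K_i$ for all $i$. An element $g\in G_0\setminus M$ of length at most $i$ is nontrivial in $G_i$, so $g\notin K_i$ by $(D_i)$. It therefore survives in the finite quotient $G_0/K_i$ of $G$. Hence $G$ is residually finite.

The uniform measure on the set from $(C_i)$ pushes forward to a probability measure on $G$ that each $s\in S$ moves by at most $2/i$ in the $\ell^1$--norm. By Reiter's criterion, $G$ is amenable.

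Let $A$ be a commensurated subset of a $G$--set, and choose $i\geqslant1$ with $|sA\triangle A|\leqslant i$ for all $s\in S$. All but finitely many orbits are contained in $A$ or disjoint from it, so the part of $A$ lying in finite orbits is transfixed. The part lying in infinite orbits is transfixed by $(B_i)$. So $G$ has property FW. Finally, $G$ is $n_i$--wide for every $i$, which is the assertion about balls. \qed

\begin{proof}[Proof of the Corollary]
An epimorphism from a finitely presented group $\Lambda$ onto $G$ lifts to an epimorphism onto $G_i$ for large $i$. The infinite group $G_i$ acts properly on a CAT(0) cube complex, so $\Lambda$ acts on that complex without a fixed point.
\end{proof}

\end{document}
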